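# Stochastic Stability of Limited Commitment Economies with Many Agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that efficient risk sharing under limited commitment forgets its initial conditions unless some first-best allocation is sustainable. The result covers any number of agents, including a continuum, with heterogeneous preferences, aggregate risk and stationary ergodic shocks. Convergence to the unique stationary allocation is exponential and uniform across the population, and no splitting condition is assumed. We apply the result to village economies, to continuum economies, and to the limit that links the two.

## 1. Introduction

This paper determines the long-run behavior of efficient risk sharing under limited commitment when there are more than two agents. The model goes back to Thomas and Worrall (1988), Kehoe and Levine (1993) and Kocherlakota (1996). It is used to study villages with many households (Ligon et al., 2002), asset prices (Alvarez and Jermann, 2000) and consumption inequality in large economies (Krueger and Perri, 2011). Working with a stationary distribution in any of these settings presumes that the initial division of the gains from trade is eventually forgotten. We show when it is.

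To see the difficulty, suppose that $N$ agents share an endowment driven by a Markov chain $Z_t$, and that each may leave for autarky at any date. An efficient arrangement gives each agent a Pareto weight, which is raised when that agent's participation constraint binds (Marcet and Marimon, 2019). The vector of weights follows a stochastic recursion

$$\lambda_t=f(\lambda_{t-1},Z_t), \tag{1.1}$$

and consumption is determined by relative weights. With two agents the relative weight is a number, and $f$ moves it to the nearest point of an interval that depends on $Z_t$. Kocherlakota (1996) used this to prove convergence for i.i.d. shocks. Foss, Shneer, Thomas and Worrall (2018) obtained convergence for Markov chains with positive transition probabilities from their theorem on monotone recursions in regenerative environments. With three or more agents, the weight needed to retain one agent depends on the weights of all the others. With a continuum of agents, the state is a distribution that moves with the aggregate shock.

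Our main result is a dichotomy that holds in all these cases. If some first-best allocation is sustainable, then the weights converge and risk sharing becomes perfect. If none is, then there is exactly one stationary efficient allocation, and every efficient allocation approaches it almost surely, exponentially fast and uniformly over the population.

Three lines of earlier work bear on this question.

First, there is the theory of monotone mixing (Hopenhayn and Prescott, 1992; Foss et al., 2018). It has recently been sharpened and, for monotone Markov models, brought to necessary and sufficient form (Foss and Scheutzow, 2024; Kamihigashi and Stachurski, 2026; Kamihigashi et al., 2026). It requires an order on the state that the dynamics preserve. Relative weights of three or more agents come with no evident order of this kind, while the weights themselves diverge.

Second, continuum economies have been solved in steady state (Broer, 2009; Krueger and Perri, 2011). Transitions and aggregate risk have been treated in closed form in production economies with special preferences and income processes (Ando et al., 2023; Krueger et al., 2024).

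Third, stochastic Perron–Frobenius theory treats random maps that are increasing and homogeneous (Evstigneev and Pirogov, 2010; Babaei et al., 2016). It takes the maps as given and assumes a form of strict monotonicity. Here the maps come from a forward-looking problem, and they leave the weight of an unconstrained agent unchanged.

We know of no earlier general convergence theorem for this model with three or more agents.

The proof has three steps. We first show that the weights are increasing and homogeneous in the initial weights, so that the Hilbert projective distance between two efficient allocations cannot grow. We then show that this distance contracts by a fixed factor over a window of given length in which all weights are raised twice. The factor does not depend on the number of agents. Finally, a backward construction in the style of Loynes (1962) shows that such windows have positive probability unless a first-best allocation is sustainable. The mixing that is usually assumed is therefore a consequence of optimality.

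Section 2 presents the model and the main theorems. Section 3 applies them to a village (Section 3.1), a continuum economy (Section 3.2) and large villages (Section 3.3). Section 4 concludes, and the Appendix contains the proofs.

## 2. The Main Model

Let $Z=(Z_t)_{t\in\mathbb Z}$ and $\xi=(\xi_t)_{t\in\mathbb Z}$ be independent stationary sequences with values in standard Borel spaces, and assume that the pair $(Z,\xi)$ is ergodic. Here $Z$ is the aggregate shock and $\xi$ is an idiosyncratic shock. There are $N$ types, with positive masses that sum to one. An *individual* is a pair $(i,\xi)$, with the type $i$ drawn according to these masses, independently of $(Z,\xi)$. Put

$$\mathcal F_t=\sigma(i,Z_s,\xi_s:s\le t),\qquad \mathcal G_t=\sigma(Z_s:s\le t),\qquad \mathbf E_t=\mathbf E[\,\cdot\mid\mathcal F_t].$$

For a random variable $X$, let $\langle X\rangle$ be its average and $\|X\|$ the essential supremum of $|X|$ over individuals, with the path of $Z$ held fixed. If $X$ is $\mathcal F_t$-measurable, both are $\mathcal G_t$-measurable and $\langle X\rangle=\mathbf E[X\mid\mathcal G_t]$. Relations between random variables hold almost surely.

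Resources per head are $Y_t=Y(Z_t)$. An individual who defaults consumes $y_t=y_i(Z_t,\xi_t)$ from then on. Type $i$ has utility $u_i$, and the discount factor is $\beta\in(0,1)$. We usually omit the index $i$.

**(A1)** For some $b>1$, both $y_t$ and $Y_t$ lie in $[1/b,b]$. Each $u_i$ is twice continuously differentiable on $(0,\infty)$, with $u_i'>0$ and $0<\gamma_0\le -cu_i''(c)/u_i'(c)\le\gamma_1<\infty$.

We normalize $u_i(1)=0$ and $u_i'(1)=1$, and define $u_i(0)$ as a limit. An *allocation* starting at date $k$ is a nonnegative $(\mathcal F_t)$-adapted process $(c_t)_{t\ge k}$ with $\langle c_t\rangle$ bounded by a constant. Unless stated otherwise, $k=0$. The allocation is *feasible* if $\langle c_t\rangle\le Y_t$ for all $t$. It is *sustainable* if, for all $t$,

$$S_t(c):=\mathbf E_t\sum_{s\ge t}\beta^{s-t}\big(u(c_s)-u(y_s)\big)\ge0. \tag{2.1}$$

**(A2)** There are $\eta>0$ and a bounded sustainable allocation $\hat c$ with $\langle\hat c_t\rangle\le Y_t-\eta$ for all $t$.

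This is a Slater condition. It holds with $\hat c=y$ if default entails a loss of resources bounded away from zero. In the finite-state village without such a loss, it fails only when autarky is the sole feasible sustainable allocation (Corollary 2).

An *initial weight* at date $k$ is an $\mathcal F_k$-measurable $\ell\ge0$ with $\langle\ell\rangle=1$ and $\ell\le L$ for some constant $L$. An allocation is *efficient* if, for some initial weight, it maximizes $\mathbf E[\ell S_k(c)]$ among feasible sustainable allocations.

*Example 1.* If $\xi$ is constant and all masses are $1/N$, there are $N$ agents and $Z_t$ lists their incomes. Given the initial state, every constrained Pareto optimum is efficient in our sense by the supporting hyperplane theorem, and we may take $L=N$.

*Example 2.* If $\xi$ is not constant, each type is a continuum of agents whose idiosyncratic risks average out. Idiosyncratic transitions may depend on aggregate shocks, since $Z_t$ and $\xi_t$ can be taken to include their own pasts.

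*Example 3.* The stationary version of a regenerative process with finite mean cycle length is ergodic, and can serve as $Z$. Starting the economy at the beginning of a cycle amounts to conditioning on an event of positive probability.

### 2.1. Efficient allocations

Let $C_i(x)=(u_i')^{-1}(1/x)$, with $C_i(0)=0$. An individual with weight $\lambda$ who faces a shadow price $q$ consumes $C(\lambda/q)$. For weights $\lambda\ge0$ with $0<\|\lambda\|<\infty$, define the market-clearing price $P_t(\lambda)$ by

$$\big\langle C(\lambda/P_t(\lambda))\big\rangle=Y_t. \tag{2.2}$$

The map $P_t$ is increasing and homogeneous of degree one.

Put $\Gamma=b^{2\gamma_1}$. A *price process* is a positive $(\mathcal G_t)$-adapted process $q$ with $q_s\ge q_t/\Gamma$ whenever $s\ge t$. Given such a process and a number $\lambda>0$, let

$$V_t(\lambda)=\varphi_t(\lambda)+\beta\,\mathbf E_t\big[V_{t+1}(\lambda)^+\big],\qquad \varphi_t(\lambda)=u(C(\lambda/q_t))-u(y_t), \tag{2.3}$$

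where $V$ is obtained by iteration from zero. This is the surplus of an individual who keeps the weight $\lambda$ and may quit at any later date. Lemma 1 in the Appendix shows that $V_t$ has a unique zero, the *threshold* $\theta_t(q)$.

**Theorem 1.** *Assume (A1) and (A2). For each initial weight $\ell\le L$ at date $k$ there is a unique efficient allocation. It is $c_t=C(\lambda_t/q_t)$, where $q$ is a price process, $\lambda_{k-1}=\ell$, and*

$$\lambda_t=\max\{\lambda_{t-1},\theta_t(q)\},\qquad q_t=P_t(\lambda_t). \tag{2.4}$$

*The pair $(\lambda,q)$ can be chosen with the following properties.*

*(a) There are positive constants $x_-,x_+,p$, depending only on $\beta,b,\gamma_0,\gamma_1,\eta,L$, such that for all $t\ge k$*

$$x_-\le\theta_t(q)/q_t\le\lambda_t/q_t\le x_+,\qquad \big\langle\mathbf 1\{\lambda_t=\lambda_{t-1}\}\big\rangle\ge p.$$

*(b) Let $(\lambda',q')$ solve (2.4) from some date $t\ge k$ onward, with $q'$ a price process. If $\lambda_{t-1}\le M\lambda'_{t-1}$ for a $\mathcal G_t$-measurable $M>0$, then $\lambda_s\le M\lambda'_s$ and $q_s\le Mq'_s$ for all $s\ge t$.*

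We call the pair $(\lambda,q)$ constructed in the proof the *multipliers* of the allocation.

*Remark 1.* The running maximum in (2.4) is a discrete-time instance of the representation of Bank and El Karoui (2004), of which He et al. (2023) give a mean-field version. Related cutoff and stopping rules under limited commitment appear in Chien and Lustig (2010) and Zhang (2013). What matters here is that thresholds increase with prices while prices increase with weights. This gives the comparison property (b).

### 2.2. Stationary ergodic environment

A vector $v=(v_1,\dots,v_N)$ of positive weights defines the *first-best allocation* $C_i(v_i/P_t(v))$. We call $v$ sustainable if this allocation is. An allocation is *stationary* if $c_t$ is a fixed function of $i$ and $(Z_{t-s},\xi_{t-s})_{s\ge0}$.

**Theorem 2.** *Assume (A1) and (A2).*

*(i) Suppose that some first-best allocation is sustainable. Then, for every efficient allocation, $\lambda_t$ increases to a bounded limit $\lambda_\infty$ and*

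$$c_t-C\big(\lambda_\infty/P_t(\lambda_\infty)\big)\to0\quad\text{a.s.}$$

*If $\ell$ depends only on the type, then $\lambda_\infty$ is the least sustainable vector $v\ge\ell$.*

*(ii) Suppose that no first-best allocation is sustainable. Then there is exactly one stationary efficient allocation $c^*$. For each $L$ there is $\alpha>0$ such that every efficient allocation with $\ell\le L$ satisfies*

$$\limsup_{t\to\infty}\frac1t\log\big\|\log c_t-\log c^*_t\big\|\le-\alpha\quad\text{a.s.} \tag{2.5}$$

*Remark 2.* The distinction between (i) and (ii) involves only the primitives. A sustainable first-best allocation is itself stationary and efficient, so history matters permanently whenever there are two of them.

*Remark 3.* The norm in (2.5) is a supremum over the population. Along almost every aggregate history, the initial conditions are forgotten by all individuals at a common rate, including those who have had a long run of bad luck.

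### 2.3. Regenerative and Markov environments

Let $\mu_t$ and $\mu^*_t$ be the cross-sectional distributions of $(i,c_t)$ and $(i,c^*_t)$. In Example 1 they simply record the consumption vectors. A *test function* is a measurable $F(z,\mu)$ that is bounded by one and is 1-Lipschitz in $\mu$ for the Wasserstein distance $W_1$.

**Corollary 1.** *In case (ii) of Theorem 2, let $c$ be efficient with $\ell\le L$, and let $F$ be a test function.*

*(a) If $Z$ is regenerative, with aperiodic cycle length of finite mean, and $A\in\mathcal G_0$ has positive probability, then $\mathbf E[F(Z_t,\mu_t)\mid A]\to\mathbf EF(Z_0,\mu^*_0)$.*

*(b) If $Z$ is an irreducible aperiodic Markov chain on a finite set, there are $K<\infty$ and $\delta<1$, independent of $c$ and $F$, such that*

$$\mathbf E\big[\|\log c_t-\log c_t^*\|\mid\mathcal G_0\big]\le K\delta^t,\qquad \big|\mathbf E[F(Z_t,\mu_t)\mid\mathcal G_0]-\mathbf EF(Z_0,\mu^*_0)\big|\le K\delta^t.$$

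### 2.4. Discussion

No order is imposed on the shocks, and the Markov chain in Corollary 1 may have zero transition probabilities. Aperiodicity is needed only for convergence in law from a given initial state. The bounds on relative risk aversion in (A1) are stronger than what the two-agent results require. They allow power utility with any profile of coefficients.

The proof does use a single perishable good, a common discount factor and an outside option that does not depend on past choices. We make no claim about economies with capital, or about general equilibrium in self-insurance models.

Our subject is efficient allocations. Economies with solvency constraints can also have inefficient equilibria. Bloise (2020) uses monotone operators to address that separate question of selection.

## 3. Applications

### 3.1. Village risk sharing

Consider Example 1 with $Y(z)=N^{-1}\sum_iy_i(z)$, where $Z$ is an irreducible aperiodic chain on a finite set with transition matrix $\pi$. This is the village economy of Ligon et al. (2002) with autarky as the only punishment. Let $r$ be the spectral radius of the matrix

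$$Q(z,z')=\beta\,\pi(z,z')\max_i\frac{u_i'(y_i(z'))}{u_i'(y_i(z))}.$$

**Corollary 2.** *Assume (A1), and let $N\ge2$. If $r\le1$, autarky is the only feasible sustainable allocation. If $r>1$, then (A2) holds and the weights satisfy (1.1), with $f$ increasing and homogeneous of degree one in $\lambda$. In that case one of the following occurs.*

*(a) Some first-best allocation is sustainable, and every efficient allocation converges almost surely to a sustainable first-best allocation.*

*(b) No first-best allocation is sustainable. The Markov chain $(c_{1t},\dots,c_{Nt},Z_t)$ has a unique stationary distribution, and converges to it geometrically from every initial condition.*

The long-run distribution is therefore independent of the initial condition if and only if at most one first-best allocation is sustainable. This is Kocherlakota's conclusion for a village of any size, with unequal risk aversion and aggregate risk.

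The criterion $r>1$ says that autarky interest rates are low. It is known in substance (Alvarez and Jermann, 2000; Bloise and Reichlin, 2011), and we prove it for completeness.

### 3.2. A continuum of agents

Consider Example 2. With one type and no aggregate shock, this is the endowment economy studied by Krueger and Perri (2011). The first best is then sustainable exactly when $u(Y)/(1-\beta)$ is at least the essential supremum of the value of autarky.

Efficient allocations are supported by the stochastic discount factor $\psi_t=\beta q_t/q_{t-1}$. Since a positive mass of individuals is unconstrained at each date,

$$\psi_t=\beta\,\big\|u'(c_t)/u'(c_{t-1})\big\|, \tag{3.1}$$

which is the pricing formula of Alvarez and Jermann (2000). Define $\psi_t^*$ from $c^*$ by (3.1).

**Corollary 3.** *In case (ii) of Theorem 2, $\log\psi_t-\log\psi_t^*\to0$ almost surely and exponentially fast.*

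*(a) If there is no aggregate shock, then from every initial weight the distribution of consumption converges geometrically to the unique stationary one. The gross interest rate $1/\psi_t$ converges geometrically to a constant $R^*\in(1,1/\beta)$.*

*(b) If $Z$ is a finite irreducible aperiodic chain, there are functions $\Psi_n$ and constants $K<\infty$, $\delta<1$ such that*

$$\mathbf E\big|\log\psi_t^*-\log\Psi_n(Z_{t-n},\dots,Z_t)\big|\le K\delta^n.$$

Part (a) is global stability of the steady state for any stationary ergodic income process. Part (b) says that in the long run a finite aggregate history can replace the cross-sectional distribution as the state for asset prices, with geometrically small error. Chien and Lustig (2010) use such a truncation to compute a related economy with collateral constraints.

### 3.3. Large villages

The contraction factor behind Theorem 2 does not depend on the number of agents. This allows us to compare finite and continuum economies over an infinite horizon.

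Take a continuum economy with one type that satisfies (A1), with $\xi$ mixing in the sense of ergodic theory. Let the endowment $e_t=e(Z_t,\xi_t)$ satisfy $y_t+\eta\le e_t\le b$, and let $Y_t=\langle e_t\rangle$. In *village $N$*, agent $j$ has the same preferences and an independent copy $\xi^j$ of $\xi$. The aggregate shock of the village is $(Z,\xi^1,\dots,\xi^N)$, and its resources per head are $N^{-1}\sum_je(Z_t,\xi_t^j)$. All these economies satisfy (A1) and (A2) with the same constants.

**Theorem 3.** *Suppose that the first best is not sustainable in the continuum economy, and let $c^*(Z,\xi)$ be its stationary efficient allocation. For each $L$ there are $N_0$ and $\alpha>0$ such that Theorem 2(ii) holds with this $\alpha$ in every village with $N\ge N_0$. The stationary efficient allocations $c^{*N}$ of the villages satisfy*

$$\mathbf E\,\frac1N\sum_{j=1}^N\big|\log c^{*N}_{j,0}-\log c^*_0(Z,\xi^j)\big|\to0,\qquad N\to\infty.$$

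Large villages thus do not forget more slowly, and the continuum model describes their stationary behavior.

## 4. Conclusion

Efficient risk sharing under limited commitment either becomes perfect or forgets its initial conditions exponentially fast. The dichotomy holds for any number of agents and any stationary ergodic environment, and the primitives determine which case occurs. The order that drives the result is an order on the Pareto weights themselves, which diverge in the second case. Combining it with homogeneity yields stability of relative weights. Whether the conclusion survives capital accumulation under aggregate risk remains open.

## Appendix

Conditional expectations are computed with fixed regular conditional distributions, so $\mathcal F_t$-measurable weights may be substituted into (2.3). By (A1), the elasticity of $C$ lies in $[1/\gamma_1,1/\gamma_0]$, and $C(1)=1$. Hence $C(b^{\gamma_1})\ge b$, $C(b^{-\gamma_1})\le1/b$ and $C(\Gamma x)\ge b^2C(x)$. It follows from (2.2) that, for all $s$ and $t$,

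$$P_t(\lambda)\le b^{\gamma_1}\|\lambda\|,\qquad P_s(\lambda)\ge P_t(\lambda)/\Gamma. \tag{A.1}$$

An initial weight $\ell\le L$ is at least $1/2$ on a set of mass at least $1/(2L)$. Therefore $P_t(\ell)\ge q_-:=\frac12(2Lb)^{-\gamma_1}$. Put

$$x_-=b^{-3\gamma_1},\qquad x_+=\max\{L/q_-,\,b^{3\gamma_1}\},\qquad \bar S=\frac{x_+^{1/\gamma_0}+b^{\gamma_1}}{1-\beta},\qquad p=\frac{\eta}{x_+\bar S}.$$

Since $u(c)\le c-1$, we have $S_t(c)\le\bar S$ whenever $c\le C(x_+)$ at all dates.

### Proof of Theorem 1

**Lemma 1.** *Let $q$ be a price process. Then $V_t$ is well defined, continuous and strictly increasing, and its zero satisfies $x_-q_t\le\theta_t\le b^{\gamma_1}q_t$.*

*(a) If $q'$ is a price process and $q_s\le Mq'_s$ for all $s\ge t$, with $M$ being $\mathcal G_t$-measurable, then $V_s(M\lambda;q)\ge V_s(\lambda;q')$ and $\theta_s(q)\le M\theta_s(q')$ for $s\ge t$. If price processes $q^n$ increase to $q$, then $\theta_t(q^n)\uparrow\theta_t(q)$.*

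*(b) Let $\ell\ge0$ be $\mathcal F_t$-measurable with $\ell/q_t$ bounded. Put $\lambda_{t-1}=\ell$, $\lambda_s=\max\{\lambda_{s-1},\theta_s\}$ and $c_s=C(\lambda_s/q_s)$ for $s\ge t$. Then $\lambda_s/q_s$ is bounded above and away from zero, and $S_s(c)=V_s(\lambda_s)\ge0$. In particular, $S_s(c)=0$ where $\lambda_s>\lambda_{s-1}$, and $S_t(c)=V_t(\ell)^+$ if $\ell>0$.*

*Proof.* For $s\ge t$ we have $\lambda/q_s\le\Gamma\lambda/q_t$, so $\varphi_s(\lambda)^+$ is bounded by an increasing function of $\lambda/q_t$. The iterates of (2.3) therefore converge geometrically and locally uniformly in $\lambda$. Continuity and monotonicity pass to the limit, and $\varphi_t$ is strictly increasing.

At $\lambda=b^{\gamma_1}q_t$ we have $V_t\ge\varphi_t\ge0$. At $\lambda=x_-q_t$ we have $\varphi_s\le0$ for all $s\ge t$, so $V_t\le0$. This locates the zero.

The first claim in (a) holds for each iterate. For the second, each iterate converges as $n\to\infty$ by dominated convergence, and the iteration error is uniform in $n$. So $V_t(\lambda;q^n)\downarrow V_t(\lambda;q)$ for each $\lambda$, and the zeros converge.

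In (b), $x_-\le\lambda_s/q_s\le\Gamma\max\{\ell/q_t,b^{\gamma_1}\}$. Since $V_{s+1}(\lambda_s)^+=V_{s+1}(\lambda_{s+1})$, equation (2.3) gives

$$V_s(\lambda_s)=u(c_s)-u(y_s)+\beta\,\mathbf E_sV_{s+1}(\lambda_{s+1}).$$

All terms are bounded, and iterating gives $V_s(\lambda_s)=S_s(c)$. ∎

**Lemma 2.** *Let $(\lambda,c)$ be as in Lemma 1(b), started no later than $t$, and suppose that $\mathbf E\sum_s\beta^sq_s<\infty$. Let $\tilde c$ be sustainable from date $t$ onward, and put*

$$\Delta_s=\lambda_s\big(u(c_s)-u(\tilde c_s)\big)-q_s(c_s-\tilde c_s).$$

*Then $\Delta_s\ge0$, with equality only where $\tilde c_s=c_s$, and*

$$\mathbf E\Big[\sum_{s\ge t}\beta^{s-t}\big(q_s\langle c_s-\tilde c_s\rangle+\langle\Delta_s\rangle\big)\,\Big|\,\mathcal G_t\Big]\le\big\langle\lambda_{t-1}\big(S_t(c)-S_t(\tilde c)\big)\big\rangle. \tag{A.2}$$

*Proof.* The claim about $\Delta_s$ follows from $\lambda_su'(c_s)=q_s$ and strict concavity.

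Let $D_s=S_s(c)-S_s(\tilde c)$. The bound $u(c)\le c-1$ and sustainability show that $\langle|D_s|\rangle$ is bounded by a constant. Also $\lambda_s$ is at most a constant times $q_s$, so all terms below are integrable.

We have $u(c_s)-u(\tilde c_s)=D_s-\beta\mathbf E_sD_{s+1}$. After summation by parts, the left side of (A.2), truncated at $s=n-1$, equals the conditional expectation of

$$\lambda_{t-1}D_t+\sum_{s=t}^{n-1}\beta^{s-t}(\lambda_s-\lambda_{s-1})D_s-\beta^{n-t}\lambda_{n-1}D_n.$$

Where $\lambda_s>\lambda_{s-1}$, we have $D_s=-S_s(\tilde c)\le0$, so the sum is nonpositive. The last term tends to zero in $L^1$, because $\beta^n\mathbf Eq_{n-1}\to0$. Let $n\to\infty$. ∎

*Existence.* By stationarity we may take $k=0$. Starting from $q_t^0=P_t(\ell)$, define

$$\lambda^n_t=\max\{\ell,\theta_0(q^n),\dots,\theta_t(q^n)\},\qquad q_t^{n+1}=P_t(\lambda_t^n),\qquad c_t^n=C(\lambda_t^n/q_t^n).$$

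Each $q^n$ is a price process, by (A.1) and because $\lambda^n_t$ increases in $t$. We have $q^1\ge q^0\ge q_-$, and Lemma 1(a) shows inductively that $q^n$ and $\lambda^n$ increase in $n$. The bounds on the thresholds give $x_-\le\lambda_t^n/q_t^n\le x_+$. By (A.1) and induction, each $q^n$ is bounded by a constant.

Since $q_t^n\le P_t(\lambda_t^n)$, we have $\langle c_t^n\rangle\ge Y_t\ge\langle\hat c_t\rangle+\eta$. Lemma 2 with $\tilde c=\hat c$ now gives

$$\eta\,\mathbf E\sum_{t\ge0}\beta^tq_t^n\le\mathbf E[\ell S_0(c^n)]\le\bar S.$$

Hence $q^n$ increases to a finite price process $q$ with $\mathbf E\sum_t\beta^tq_t<\infty$. By Lemma 1(a) and dominated convergence in (2.2), the limits $(\lambda,q)$ satisfy (2.4). The allocation $c=C(\lambda/q)$ exhausts resources, and it is sustainable by Lemma 1(b).

*Optimality and uniqueness.* If $\tilde c$ is feasible and sustainable, then $\langle c_s-\tilde c_s\rangle\ge0$. So (A.2) at $t=0$ gives $\mathbf E[\ell S_0(c)]\ge\mathbf E[\ell S_0(\tilde c)]$, strictly unless $\tilde c=c$.

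*Part (a).* The bounds on $\lambda_t/q_t$ pass to the limit. Lemma 2 with $\tilde c=\hat c$ gives

$$q_t\le\mathbf E\Big[\sum_{s\ge t}\beta^{s-t}q_s\,\Big|\,\mathcal G_t\Big]\le\frac{\langle\lambda_{t-1}S_t(c)\rangle}{\eta}\le\frac{q_t}{p}\big\langle\mathbf 1\{S_t(c)>0\}\big\rangle. \tag{A.3}$$

Thus $S_t(c)>0$ on a set of mass at least $p$, and on this set $\lambda_t=\lambda_{t-1}$.

*Part (b).* We show by induction on $n$ that $q_s^n\le Mq'_s$ for all $s\ge t$. For $n=0$ this follows from $\ell\le\lambda_{t-1}\le M\lambda'_s$.

If it holds for $n$, then $\theta_s(q^n)\le M\theta_s(q')\le M\lambda'_s$ for $s\ge t$. Also $\lambda^n_{t-1}\le\lambda_{t-1}\le M\lambda'_{t-1}$. Therefore $\lambda_s^n\le M\lambda'_s$, and so $q_s^{n+1}\le Mq'_s$. Let $n\to\infty$. ∎

### Proof of Theorem 2

Fix $L$. Let $(\lambda,q)$ and $(\lambda',q')$ be multipliers, started at possibly different dates no later than $k$, from initial weights bounded by $L$. Their Hilbert projective distance at date $s$ is

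$$d_s=\log\|\lambda_s/\lambda'_s\|+\log\|\lambda'_s/\lambda_s\|.$$

By Theorem 1(a), $d_s\le D:=2\log(x_+/x_-)$. Put $M=\|\lambda_k/\lambda_k'\|$ and, for $s\ge k$,

$$g_s=\log(M\lambda'_s/\lambda_s),\qquad \bar g_s=\log(Mq'_s/q_s).$$

Exchanging the two allocations turns these quantities into $h_s=d_k-g_s$ and $\bar h_s=d_k-\bar g_s$.

By Theorem 1(b), and by (2.2) when $s=k$, all four are nonnegative. Since $d_s$ is the length of the essential range of $g_s$ over individuals, $d_s$ is nonincreasing. Also

$$g_s-\bar g_s=\log(\lambda'_s/q'_s)-\log(\lambda_s/q_s), \tag{A.4}$$

which at $s=k$ gives

$$\|\log c_k-\log c'_k\|\le d_k/\gamma_0. \tag{A.5}$$

**Lemma 3.** *There are $w,\kappa\in(0,1]$, depending only on $\beta,b,\gamma_0,\gamma_1,L$, such that for $s>k$:*

*(a) $\bar g_s\ge w\langle g_s\rangle$;*

*(b) $g_s\ge g_{s-1}$ where $\lambda_s=\lambda_{s-1}$, and $g_s\ge\kappa\bar g_s$ where $\lambda_s>\lambda_{s-1}$.*

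*The same statements hold for $h$ and $\bar h$, with $\lambda'$ in place of $\lambda$.*

*Proof.* By (A1), on $[x_-,x_+]$ the derivatives of $C(x)$ and $u(C(x))$ with respect to $\log x$ lie in intervals $[w_0,w_1]$ and $[\sigma_0,\sigma_1]$. Their endpoints are positive and independent of the type.

(a) By (A.4) and the mean value theorem, $c'_s-c_s=\omega(g_s-\bar g_s)$ with $\omega\in[w_0,w_1]$. Both allocations exhaust resources, so $\bar g_s=\langle\omega g_s\rangle/\langle\omega\rangle$. Take $w=w_0/w_1$.

(b) The first claim holds because $\lambda'_s\ge\lambda'_{s-1}$. For the second, multiply $(\lambda',q')$ by $M$, so that $q\le q'$ from date $s$ onward. Let primes on $\varphi,V,\theta$ refer to $q'$, and put $\epsilon=\log(\theta'_s/\theta_s)\ge0$. Where $\lambda_s>\lambda_{s-1}$, we have $\lambda_s=\theta_s$ and $\lambda'_s\ge\theta'_s$, so $g_s\ge\epsilon$. It suffices to prove that $\epsilon\ge\kappa\bar g_s$, and we may assume $\epsilon<\bar g_s$.

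The ratios $\theta_s/q_s$ and $\theta'_s/q'_s$ lie in $[x_-,x_+]$, and their logarithms differ by $\bar g_s-\epsilon$. Hence

$$\varphi_s(\theta_s)-\varphi'_s(\theta'_s)\ge\sigma_0(\bar g_s-\epsilon).$$

Now apply Lemma 1(b) at date $s+1$ and prices $q'$, once with starting weight $\theta_s$ and once with $\theta'_s$. At each date $t>s$, the two resulting weights lie between $\theta'_t$ and $\lambda'_t$, and their logarithms differ by at most $\epsilon$. Together with Lemma 1(a), this gives

$$V_{s+1}(\theta_s)^+\ge V'_{s+1}(\theta_s)^+\ge V'_{s+1}(\theta'_s)^+-\frac{\sigma_1\epsilon}{1-\beta}.$$

Substituting both estimates into (2.3) yields

$$0=V_s(\theta_s)-V'_s(\theta'_s)\ge\sigma_0(\bar g_s-\epsilon)-\frac{\beta\sigma_1\epsilon}{1-\beta}.$$

So we may take $\kappa=\sigma_0/\big(\sigma_0+\beta\sigma_1/(1-\beta)\big)$. ∎

**Lemma 4.** *Let $j\ge n\ge1$, $T=j+n$, $a=\kappa wp/2$ and $\rho=1-a^T/2$. Along any aggregate path on which $\lambda_{k+n}>\lambda_k$ and $\lambda'_{k+T}>\lambda'_{k+j}$ for almost all individuals, $d_{k+T}\le\rho\,d_k$.*

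*Proof.* Write $d=d_k$ and assume $d>0$. There are two cases.

Suppose first that $\bar g_s\ge wpd/4$ for all $s\in(k,k+n]$. Every individual's weight $\lambda$ is raised at some date in this interval. Applying Lemma 3(b) from the last such date gives $g_{k+n}\ge\kappa wpd/4=ad/2$. Since $g_{k+n}\le d$, we obtain $d_{k+T}\le d_{k+n}\le(1-a/2)d\le\rho d$.

Suppose instead that $\bar g_m<wpd/4$ for some $m\in(k,k+n]$. By Lemma 3(a), $\langle g_m\rangle<pd/4$. By Markov's inequality, the set of individuals $A=\{h_m\ge d/2\}$ has mass greater than $1-p/2$. We claim that, for $s\ge m$,

$$h_s\ge a^{s-m}d/2\quad\text{on}\quad A_s:=A\cup\{\lambda'_s>\lambda'_m\}. \tag{A.6}$$

This is true for $s=m$. Suppose it holds for $s$. By Theorem 1(a), the set $A\cap\{\lambda'_{s+1}=\lambda'_s\}$ has mass at least $p/2$, and on it $h_{s+1}\ge h_s\ge a^{s-m}d/2$. Lemma 3(a) then gives

$$\bar h_{s+1}\ge(wp/2)\,a^{s-m}d/2.$$

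By Lemma 3(b), every individual whose weight $\lambda'$ is raised at $s+1$ has $h_{s+1}\ge a^{s+1-m}d/2$. The remaining members of $A_{s+1}$ belong to $A_s$ and have $h_{s+1}\ge h_s$. This proves (A.6).

Since $m\le k+j$, the set $A_{k+T}$ contains almost all individuals. Thus $a^Td/2\le h_{k+T}\le d$, and $d_{k+T}\le\rho d$. ∎

Let $(\lambda^{[k]},q^{[k]},c^{[k]})$ be the multipliers and allocation started at date $k$ from $\ell\equiv1$. These are time shifts of one another. For a given $n\ge1$, define the event

$$B_k=\big\{q^{[k+1]}_{k+n}>2x_+/x_-^2\big\}\in\mathcal G_{k+n}.$$

Any multipliers started no later than $k$ satisfy $\lambda_k\ge x_-q_k$. Theorem 1(b) therefore gives $q_s\ge x_-q_kq_s^{[k+1]}$ for $s>k$. Consequently

$$\lambda_{k+n}\ge x_-q_{k+n}>2x_+q_k\ge2\lambda_k\quad\text{on }B_k. \tag{A.7}$$

**Lemma 5.** *(a) Let $\ell$ depend only on the type, and suppose that the weights started from $\ell$ are bounded by a constant. Then they converge almost surely to a sustainable vector $v\ge\ell$.*

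*(b) No first-best allocation is sustainable if and only if $\mathbf P(B_0)>0$ for some $n$.*

*Proof.* (a) Let $\lambda^{k}$ be the weights started from $\ell$ at date $k$. Since $\lambda^{k-1}_{k-1}\ge\ell$, Theorem 1(b) shows that $\lambda_t^k$ increases as $k\downarrow-\infty$. The limit $v_t$ is bounded, positive, stationary and nondecreasing in $t$. Its mean does not depend on $t$, so neither does $v_t$. By ergodicity it is a function $v$ of the type alone.

The corresponding allocations converge to $C(v/P_t(v))$, which is sustainable by bounded convergence. Finally, $(i,\lambda^0_t)$ has the same law as $(i,\lambda_0^{-t})$. Hence $\lambda_t^0\to v$ in probability, and also almost surely because the sequence is monotone.

(b) If $\mathbf P(B_0)=0$ for every $n$, then $q^{[1]}$ and $\lambda^{[1]}$ are bounded by constants, and (a) provides a sustainable vector.

Conversely, let $v$ be sustainable. At prices $P_t(v)$, iterating (2.3) shows that $V_t(v)$ is at least the surplus of the first-best allocation, which is nonnegative. So $\theta_t\le v$, and the constant weights $v$ solve (2.4). By Theorem 1(b), the weights of every efficient allocation are bounded. If $\mathbf P(B_0)>0$, infinitely many $B_k$ would occur almost surely, and (A.7) would make the weights unbounded. ∎

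*Part (i).* The last paragraph shows that $\lambda_t$ is bounded, so it increases to a limit $\lambda_\infty$. As a function of resources $Y\in[1/b,b]$, the price that clears the market at weights $\lambda_t$ increases to the price at weights $\lambda_\infty$. The convergence is uniform by Dini's theorem. Thus $q_t/P_t(\lambda_\infty)\to1$, which gives the stated limit for $c_t$.

If $\ell$ depends only on the type, then $\lambda_\infty$ is a sustainable vector by Lemma 5(a). By Theorem 1(b) with $M=1$, it lies below every sustainable $v\ge\ell$.

*Part (ii).* Choose $n$ with $\mathbf P(B_0)>0$. By Poincaré recurrence there is $j\ge n$ with $\varepsilon:=\mathbf P(B_0\cap B_j)>0$. Put $T=j+n$, and call the window $[k,k+T]$ *good* if $B_k\cap B_{k+j}$ occurs. By (A.7), Lemma 4 applies to every good window.

Let $\nu(k,t)$ be the largest number of good windows in $[k,t]$ with disjoint interiors. It is at least $1/T$ times the total number of good windows in $[k,t]$. The ergodic theorem therefore gives

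$$\liminf_{t\to\infty}\nu(0,t)/t\ge\varepsilon/T,\qquad \lim_{k\to-\infty}\nu(k,t)=\infty.$$

By Lemma 4 and (A.5), any two efficient allocations started no later than $k$, from weights bounded by $L$, satisfy

$$\|\log c_t-\log c'_t\|\le(D/\gamma_0)\,\rho^{\nu(k,t)}. \tag{A.8}$$

Hence $c_t^{[k]}$ converges as $k\to-\infty$, uniformly over individuals. Its limit $c_t^*$ is stationary and does not depend on $L$. It is feasible and sustainable by bounded convergence. Passing to the limit shows that (A.8) also holds with $c'=c^*$. This proves (2.5) with $\alpha=\varepsilon|\log\rho|/T$.

To see that $c^*$ is efficient, let $\tilde c$ be feasible and sustainable from date $0$. Apply (A.2) to $c^{[k]}$ at $t=0$, for $k<0$, and divide by $q^{[k]}_{-1}$. This gives

$$\Big\langle\big(S_0(c^{[k]})-S_0(\tilde c)\big)\big/u'(c^{[k]}_{-1})\Big\rangle\ge0.$$

Letting $k\to-\infty$ shows that $c^*$ is efficient for the initial weight proportional to $1/u'(c^*_{-1})$, which is bounded.

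Finally, if $c$ is stationary and efficient, then $c_t-c_t^*$ is a stationary sequence that tends to zero. So $c=c^*$. ∎

### Proof of Corollary 1

(a) The stationary version of an aperiodic regenerative process with finite mean cycle length is mixing. This follows from its convergence in total variation (Asmussen, 2003, Chapters VI and VII). Since $F(Z_t,\mu_t^*)$ is the time shift of a bounded function of $Z$, we obtain $\mathbf E[F(Z_t,\mu^*_t)\mid A]\to\mathbf EF(Z_0,\mu_0^*)$. By (2.5), $F(Z_t,\mu_t)-F(Z_t,\mu_t^*)\to0$ almost surely, and bounded convergence completes the argument.

(b) By the Markov property and induction on the construction in Theorem 1, both $q_t^{[k]}$ and the cross-sectional distribution $\mu_t^{[k]}$ depend only on $(Z_k,\dots,Z_t)$. So there is a word of length $T$, of positive probability, whose occurrence makes a window good.

By irreducibility there is $n_0$ such that each block of $n_0$ dates contains a good window with conditional probability bounded away from zero. Hence

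$$\mathbf E\big[\rho^{\nu(k,t)}\mid\mathcal G_k\big]\le K\delta^{t-k} \tag{A.9}$$

for some $K$ and $\delta<1$. With (A.8), this gives the first bound.

For the second, take $k=\lfloor t/2\rfloor$. By (A.8) and (A.9), replacing either $\mu_t$ or $\mu_t^*$ by $\mu_t^{[k]}$ changes the expectation of $F$ by a geometrically small amount. The conditional law of $(Z_k,\dots,Z_t)$ given $\mathcal G_0$ is geometrically close in total variation to its stationary law. Combining these estimates, and enlarging $K$ and $\delta$, gives the claim. ∎

### Proof of Corollary 2

Let $\chi>0$ satisfy $Q\chi=r\chi$.

*The case $r\le1$.* Let $c$ be feasible and sustainable. Then $c_{it}\le Nb$, and $s_t=\sum_iS_{it}(c)/u_i'(y_{it})$ is bounded and nonnegative. Let $\tilde{\mathbf E}$ refer to the chain whose transitions after date $0$ are $\tilde\pi(z,z')=Q(z,z')\chi(z')/(r\chi(z))$. This matrix has the same zero entries as $\pi$.

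Strong concavity of the $u_i$ on $(0,Nb]$, feasibility and $r\le1$ give, for some $\epsilon>0$,

$$\frac{s_t}{\chi(Z_t)}\le-\epsilon|c_t-y_t|^2+\tilde{\mathbf E}\Big[\frac{s_{t+1}}{\chi(Z_{t+1})}\,\Big|\,\mathcal G_t\Big]. \tag{A.10}$$

Thus $\sum_t\tilde{\mathbf E}|c_t-y_t|^2<\infty$. By concavity,

$$s_t\le K\sum_{m\ge0}\beta^m\,\mathbf E\big[|c_{t+m}-y_{t+m}|\mid\mathcal G_t\big].$$

Because $\pi$ is at most a constant times $\tilde\pi$, the $\tilde{\mathbf E}$-expectation of each term tends to zero as $t\to\infty$. Dominated convergence gives $\tilde{\mathbf E}s_t\to0$. But $\tilde{\mathbf E}[s_t/\chi(Z_t)]$ is nonnegative and nondecreasing, so it is zero for all $t$. Then (A.10) gives $c=y$.

*The case $r>1$.* Let $\iota(z,z')$ be an agent who attains the maximum in the definition of $Q(z,z')$. Put

$$J_{it}=u_i'(y_{it})\,\chi(Z_t)\,\mathbf 1\{i=\iota(Z_{t-1},Z_t)\},\qquad \hat c_{it}=y_{it}+\epsilon\Big(\frac{J_{it}-\beta\mathbf E_tJ_{i,t+1}}{u_i'(y_{it})}+\zeta\Big),$$

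where $0<N\zeta<(r-1)\min\chi$. Then

$$\sum_i(\hat c_{it}-y_{it})=\epsilon\big((1-r)\chi(Z_t)+N\zeta\big),$$

which is negative and bounded away from zero. For small $\epsilon>0$, Taylor's theorem gives $u_i(\hat c_{it})-u_i(y_{it})\ge\epsilon(J_{it}-\beta\mathbf E_tJ_{i,t+1})$. Hence $S_{it}(\hat c)\ge\epsilon J_{it}\ge0$, and (A2) holds.

Take $L=N$. By the Markov property, the first weight $\lambda_k$ constructed in Theorem 1 is a function $f(\ell,Z_k)$. Extend $f$ to all nonzero $\ell\ge0$ by homogeneity. Theorem 1(b) shows that $f$ is increasing. Applied in both directions, it also shows that multipliers restarted at date $t$ from $\lambda_{t-1}$ coincide with the original ones up to scale. This gives (1.1).

An increasing homogeneous map is continuous on positive vectors, and $\lambda_{t-1}$ is proportional to $(1/u_i'(c_{i,t-1}))_i$. Therefore $c_t$ is a continuous function of $(c_{t-1},Z_t)$, and $(c_t,Z_t)$ is a Markov chain.

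Statement (a) is Theorem 2(i). In case (b), $c^*$ obeys the same recursion by continuity, so the law of $(c_0^*,Z_0)$ is stationary for the chain. Corollary 1(b) gives geometric convergence to this law from every initial condition, and hence uniqueness. ∎

### Proof of Corollary 3

By (3.1) and (A1),

$$|\log\psi_t-\log\psi^*_t|\le\gamma_1\big(\|\log c_t-\log c_t^*\|+\|\log c_{t-1}-\log c_{t-1}^*\|\big).$$

The first claim follows from (2.5). For (b), take $\Psi_n$ to be the date-$t$ discount factor of $c^{[t-n]}$, and use (A.8) and (A.9).

In (a), $\psi^*$ is a constant, and convergence follows from Corollary 1(b) for a chain with one state. Each event $B_k$ is now certain, so (A.7) shows that $q_t$ grows exponentially. Hence $\psi^*>\beta$. By (A.3), $\sum_{s\ge t}\beta^{s-t}q_s/q_t\le1/p$. Letting $t\to\infty$ and using Fatou's lemma gives $\sum_{m\ge0}(\psi^*)^m\le1/p$. Hence $\psi^*<1$. ∎

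### Proof of Theorem 3

The constants $x_\pm,p,w,\kappa$ are common to all the economies. Let $(\lambda^N,q^N,c^N)$ and $(\lambda,q,c)$ be started at date $0$ from $\ell\equiv1$, in village $N$ and in the continuum respectively. Write $\langle\cdot\rangle_N$ for averages over villagers.

*Step 1: consumption converges at each date.* Assign to villager $j$ the weights and consumption that the continuum gives to an individual with shocks $\xi^j$. The other villagers' shocks are independent of $(Z,\xi^j)$, so observing them does not alter the thresholds at prices $q$. Lemma 2 thus applies in the village to both triples, with each allocation serving as $\tilde c$ for the other.

Add the two inequalities at $t=0$ and take expectations. The right sides cancel. Weights are at least one and consumption lies in a fixed compact interval, so $\Delta_t\ge\epsilon(c_t^N-c_t)^2$ for a constant $\epsilon>0$. We obtain

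$$\epsilon\,\mathbf E\sum_{t\ge0}\beta^t\big\langle(c_t^N-c_t)^2\big\rangle_N\le\mathbf E\sum_{t\ge0}\beta^t(q_t^N+q_t)\,\big|\langle e_t-c_t\rangle_N\big|. \tag{A.11}$$

Given $Z$, the quantity $\langle e_t-c_t\rangle_N$ is an average of $N$ bounded i.i.d. variables with mean zero. It therefore tends to zero in $L^1$.

From (A.3) and $\lambda_{t-1}\le x_+q_{t-1}$ we get $q_t\le q_{t-1}/p$, with the convention $q_{-1}=1$. So $q_t\le p^{-t-1}$. Inequality (A.3) also shows that $R_t=\mathbf E\sum_{s\ge t}\beta^sq_s$ satisfies $R_t\le(R_t-R_{t+1})/p$, whence $R_t\le(1-p)^t/p$. The same bounds hold for $q^N$.

Each term on the right of (A.11) thus tends to zero, and the tails are small uniformly in $N$. Hence $\mathbf E\langle|c_t^N-c_t|\rangle_N\to0$ for each $t$.

*Step 2: prices converge at each date.* Put $x_t=\lambda_t/q_t=1/u'(c_t)$, with $x_{-1}=1$, and define $x^N_t$ likewise. Let

$$U=\log\frac{q_t^N}{q^N_{t-1}}-\log\frac{q_t}{q_{t-1}},\qquad H=\log\frac{x_t^N}{x^N_{t-1}}-\log\frac{x_t}{x_{t-1}}.$$

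Step 1 gives $\mathbf E\langle|H|\rangle_N\to0$, and

$$U+H=\log(\lambda_t^N/\lambda^N_{t-1})-\log(\lambda_t/\lambda_{t-1}).$$

The right side is nonpositive for at least a fraction $p$ of the villagers, by Theorem 1(a) for the village. It is nonnegative for those with $\lambda_t=\lambda_{t-1}$. By Theorem 1(a) for the continuum and the conditional law of large numbers, these form a fraction at least $p/2$ with probability tending to one. On that event $|U|\le(2/p)\langle|H|\rangle_N$. It follows that $q_t^N\to q_t$ in probability for each $t$.

*Step 3: the infinite horizon.* Choose $n$, $j$ and $\varepsilon$ for the continuum as in the proof of Theorem 2(ii), and use the same $n$ and $j$ to define $B_k^N$ and $\nu^N$ in the villages. Since $B_k$ is defined by a strict inequality, Step 2 gives $\mathbf P(B_k\setminus B_k^N)\to0$.

For large $N$, good windows therefore have probability at least $\varepsilon/2$ in village $N$. By Lemma 5(b), no first-best allocation is sustainable there, and (2.5) holds with $\alpha=\varepsilon|\log\rho|/(2T)$.

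For fixed $t$, we also have $\nu^N(0,t)\ge\nu(0,t)$ with probability tending to one. Stationarity, Step 1 and (A.8) in both economies now give

$$\limsup_{N\to\infty}\mathbf E\big\langle|\log c_0^{*N}-\log c_0^*|\big\rangle_N\le\frac{2D}{\gamma_0}\,\mathbf E\rho^{\nu(0,t)}.$$

The right side tends to zero as $t\to\infty$. ∎
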